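\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Resolvent estimates in variable negative curvature]{$L^p$ resolvent estimates for simply connected manifolds of variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the uniform $(L^r,L^s)$ resolvent estimates of Huang and Sogge from hyperbolic space to variable negative curvature. On the universal cover of any closed negatively curved manifold they hold for all large spectral parameters $\zeta$, however close to the spectrum, and we determine exactly the exponents for which this is so. On a general simply connected manifold of pinched negative curvature and bounded geometry they hold up to a distance $|\zeta|^{-N}$ from the positive axis, for every $N$, and no rapidly decreasing function can replace these powers.
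\end{abstract}

\maketitle

\section{Introduction and main results}

Let $n\ge3$. Kenig, Ruiz and Sogge \cite{KRS} proved that, for exponents $1<r<s<\infty$ with
\begin{equation}\label{krs}
n(\tfrac1r-\tfrac1s)=2,\qquad \min(\tfrac1r-\tfrac12,\ \tfrac12-\tfrac1s)>\tfrac1{2n},
\end{equation}
the inequality
\begin{equation}\label{sob}
\|u\|_{L^s}\le C\|(\Delta+\zeta)u\|_{L^r},\qquad u\in C_0^\infty,
\end{equation}
holds on $\R^n$ with $C$ independent of $\zeta\in\C$. Huang and Sogge \cite{HS} treated the other simply connected space forms. On the sphere, $\zeta$ has to stay outside a parabola. On hyperbolic space $\mathbb H^n$ they obtained \eqref{sob} for the exponents \eqref{krs} and all $\zeta$ with $|\zeta-(\frac{n-1}2)^2|\ge1$.

Germain and L\'eger \cite{GL} later enlarged the range of exponents on $\mathbb H^n$, and Chen and Hassell \cite{CH} proved Stein--Tomas estimates on nontrapping asymptotically hyperbolic manifolds. These works use explicit kernels or a model at infinity. When there is no such model, the results known to us stop at a logarithmic scale. On closed manifolds of nonpositive curvature, \eqref{sob} holds in part of the range \eqref{krs} if $|\Im\sqrt\zeta|\gtrsim1/\log|\zeta|$; see \cite{BSSY,SY,BHSS}. On manifolds of bounded geometry and pinched negative curvature, Huang, Sogge, Tao and Zhang \cite{HSTZ} proved lossless bounds for spectral windows $[\la,\la+1/\log\la]$.

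Throughout, $X$ is a complete simply connected manifold of dimension $n\ge3$ whose sectional curvatures $K$ and curvature tensor $\mathrm{Rm}$ satisfy
\begin{equation}\label{geom}
\sup K<0,\qquad \sup|\nabla^k\mathrm{Rm}|<\infty,\quad k=0,1,2,\dots.
\end{equation}
With $r'$ the exponent conjugate to $r$, our range of exponents is
\begin{equation}\label{range}
\begin{gathered}
1<r<2<s<\infty,\qquad n(\tfrac1r-\tfrac1s)\le2,\qquad \min(\tfrac1{r'},\tfrac1s)\ge\tfrac{n-3}{2n},\\
\text{with at least one of the last two inequalities strict.}
\end{gathered}
\end{equation}
This is a polygon in the $(\frac1r,\frac1s)$ plane, and \eqref{krs} is one of its sides.

Our first result concerns manifolds with a compact quotient. No assumption is made on the pinching constant.

\begin{theorem}\label{cover}
Let $X$ be the universal cover of a closed manifold of dimension $n\ge3$ with negative sectional curvatures, and let $1<r,s<\infty$. There are constants $C,\Lambda$ such that
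\begin{equation}\label{res}
\|(\Delta+\zeta)^{-1}\|_{L^r(X)\to L^s(X)}\le C
\end{equation}
for all $\zeta\in\C\setminus[0,\infty)$ with $|\zeta|\ge\Lambda$ if and only if \eqref{range} holds. In that case \eqref{sob} holds on $X$ for all $\zeta\in\C$ with $|\zeta|\ge\Lambda$.
\end{theorem}

Without a compact quotient, a thin neighborhood of the positive axis has to be removed.

\begin{theorem}\label{general}
Let $X$ satisfy \eqref{geom} and let $r,s$ satisfy \eqref{range}. For every $N$ there are constants $C,\Lambda$ such that \eqref{sob} and \eqref{res} hold whenever
\begin{equation}\label{region}
|\zeta|\ge\Lambda,\qquad \dist(\zeta,[0,\infty))\ge|\zeta|^{-N}.
\end{equation}
Conversely, let $h(t)>0$ be $O(t^{-N})$ for every $N$ as $t\to\infty$. Then there are a manifold satisfying \eqref{geom}, with $\sup|K+1|$ as small as we wish, and a sequence $t_k\to\infty$, such that $\|(\Delta+t_k+ih(t_k))^{-1}\|_{L^r\to L^s}\to\infty$ for all $1<r<2<s<\infty$.
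\end{theorem}

The upper bounds in both theorems follow from a more precise statement. Put $\delta=\frac1r-\frac1s$ and
\begin{equation}\label{tau}
\begin{aligned}
\tau(r,s)&=\max\bigl(\tfrac{n-1}2\delta-1,\ \tfrac{n-3}2-\tfrac ns,\ \tfrac{n-3}2-\tfrac n{r'}\bigr),\\
\sigma(r,s)&=\max\bigl(n\delta-2,\ \tau(r,s)\bigr).
\end{aligned}
\end{equation}
The exponent $\sigma$ also occurs in the Euclidean estimates of Kwon and Lee \cite{KL}, when $\Im\sqrt\zeta=1$.

\begin{theorem}\label{size}
Let $1<r<2<s<\infty$ and $n\delta\le2$. For $X$ and $\zeta$ as in Theorem~\ref{cover}, or as in \eqref{geom} and \eqref{region}, with $\Lambda$ large enough,
\begin{equation}\label{sharp}
\|(\Delta+\zeta)^{-1}\|_{L^r\to L^s}\le C|\zeta|^{\sigma(r,s)/2},
\end{equation}
with an additional factor $\log|\zeta|$ if $\min(r',s)=\frac{2n}{n-1}$. If also $|\Im\sqrt\zeta|\le1$, the norm is at least $c|\zeta|^{\sigma(r,s)/2}$.
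\end{theorem}

Let $P=\sqrt{-\Delta}$. Since $\mathbf 1_{[\la,\la+\mu]}(P)\le C\la\mu\Im(P^2-(\la+i\mu)^2)^{-1}$, the case $(r,s)=(q',q)$ gives, for large $\la$ and $2<q\le\frac{2n}{n-2}$,
\[
\|\mathbf 1_{[\la,\la+\mu]}(P)\|_{L^2\to L^q}\le C\mu^{1/2}\la^{\max(\frac{n-1}2(\frac12-\frac1q),\ \frac{n-1}2-\frac nq)} .
\]
This holds for $\la^{-N}\le\mu\le1$ under \eqref{geom}, and for all $0<\mu\le1$ on the covers in Theorem~\ref{cover}. It extends the Stein--Tomas estimate of \cite{HS} and, for simply connected manifolds, improves on the logarithmic windows of \cite{HSTZ}.

Our methods work at high energy, and $\Lambda$ depends on $X$ and the exponents. On $\mathbb H^n$ bounded values of $\zeta$ cause no difficulty: the resolvent kernel is then $O(d^{2-n})$ at distance $d\le1$ and $O(e^{-(n-1)d/2})$ for $d\ge1$, so Lemma~\ref{KS} and the Hardy--Littlewood--Sobolev inequality apply. Thus Theorem~\ref{cover} recovers the hyperbolic theorem of \cite{HS}. We do not know whether $\Lambda=0$ is allowed on every cover. We also have nothing to add in the case of the sphere.

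The proof has three parts. First we put Hadamard's parametrix in exponential form. The resulting kernel solves the Helmholtz equation with relative error $O(\la^{-M})$ at all distances, where $\la=|\zeta|^{1/2}$. For earlier long-time WKB constructions see B\'erard \cite{Be} and Nonnenmacher and Zworski \cite{NZ}. Next we show that if the true kernel is close to this parametrix, then it is almost multiplicative along geodesics. This is an oscillatory version of the inequalities of Ancona \cite{An}, in the strong form used by Gou\"ezel and Lalley \cite{GoL}. Finally we improve the assumed closeness at distances $O(\log\la)$, which allows a continuity argument in $\Im\zeta$. In the region \eqref{region} an $L^2$ estimate does this. Closer to the axis we need cancellation. We get it from a transfer operator in the spirit of Dolgopyat \cite{Do}, using Liverani's theorem on exponential mixing \cite{Li}.

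The parametrix is estimated in \S2 and compared with the resolvent in \S3. The cancellation needed on universal covers is proved in \S4, and the lower bounds in \S5. Three propositions of a more routine nature are proved in an appendix.

\section{Estimates for the parametrix}

We scale the metric so that $-\kappa^2\le K\le-1$. We write $d=d(x,y)$ for the distance and $[x,y]$ for the geodesic segment, and we identify operators with their kernels. Up to an additive constant, the segments joining a bounded number of points are isometric to a tree \cite[Ch.~2]{GH}. We use this without comment to estimate distances between segments. Let $\pi_t(y,w)$ be the point of $[y,w]$ at distance $t$ from $y$. Comparison of Jacobi fields gives
\begin{equation}\label{jacobi}
|D_w\pi_t(y,w)|\le e^{t-d(y,w)}.
\end{equation}

Define $J$ by $dx=J(x,y)\,dt\,d\omega$ in the polar coordinates $x=\exp_y(t\omega)$. It is symmetric in $x,y$. Put $W=J^{-1/2}$ for $d\ge1$, $W=1$ for $d<1$, and $W_\nu=e^{-\nu d}W$. By volume comparison and the definition of $J$,
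\begin{equation}\label{W}
C^{-1}e^{-Cd}\le W\le Ce^{-d},\qquad \int_{k\le d(x,y)\le k+1}W(x,y)^2\,dx\le C.
\end{equation}

A family of tensor fields $F(\cdot,y)$, defined for $d\ge1$, will be called \emph{regular} if each $\nabla_x^kF$, $k\ge0$, is bounded and, for every $\theta<1$,
\[
|\nabla_x^kF(x,y)-\nabla_x^kF(x,y')|\le C_{k,\theta}\,e^{-\theta d}\qquad\text{if } d\ge3,\ d(y,y')\le1 .
\]
Products, contractions and $x$-derivatives of regular families are regular. A function $F(x,y)$ is \emph{admissible} if it is bounded on $\{d=1\}$ and $\nabla_xF$ is regular.

\begin{proposition}\label{adm}
{\rm(a)} The functions $d$ and $\log J$ are admissible. So is any function $F$ such that $\langle\nabla_xd,\nabla_xF\rangle$ is regular and each $\nabla_x^kF$, $k\ge0$, is bounded on $\{1\le d\le2\}$.

{\rm(b)} Let $F$ be admissible. If $d\ge4$, then $F$ changes by $O(1)$ when $x$ and $y$ move by at most one. If $D=\dist([x,x'],[y,y'])\ge3$, then
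\begin{equation}\label{four}
|F(x,y)-F(x',y)-F(x,y')+F(x',y')|\le Ce^{-D/2}.
\end{equation}
\end{proposition}

In particular $W$ changes by a bounded factor under unit moves. Applying \eqref{four} to $\log J$, with $x',y'\in[x,y]$ at distance two on either side of a given point of $[x,y]$, we also get
\begin{equation}\label{mult}
W(x,y)\approx W(x,p)W(p,y)\qquad\text{if }\dist(p,[x,y])=O(1).
\end{equation}
This gives a substitute for the Kunze--Stein inequality on $\mathbb H^n$ (cf.\ \cite{AP}).

\begin{lemma}\label{KS}
For $0<\nu\le1$,
\begin{equation}\label{conv}
\int W_\nu(x,w)W_{2\nu}(w,y)\,dw\le C\nu^{-2}W_\nu(x,y).
\end{equation}
For $\nu>0$ and $1\le p\le2$, $W_\nu$ is bounded from $L^p$ to $L^2$. If $1<r<2<s<\infty$, then $W_{-\e}$ is bounded from $L^r$ to $L^s$ for some $\e>0$.
\end{lemma}

\begin{proof}
Let $p_k=\pi_k(y,x)$ for integers $0\le k\le d$. If the point of $[x,y]$ nearest to $w$ is within distance one of $p_k$, then by \eqref{mult} the integrand is at most $CW_\nu(x,y)e^{-\nu k}W_\nu(w,p_k)^2$. Integrating with \eqref{W} and summing in $k$ gives \eqref{conv}. Schur's test now gives the $L^2$ bound, and \eqref{W} gives the $L^1\to L^2$ bound.

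For the last claim we may assume $s\le r'$, by duality. Define $\theta\in(0,1)$ and $p\in(1,2]$ by
\begin{equation}\label{theta}
\tfrac1s=\tfrac\theta2,\qquad \tfrac1r=1-\theta+\tfrac\theta p .
\end{equation}
Take $\nu>0$ so small that $\e=1-\theta-\theta\nu>0$. Then $W_{-\e}=W_{-1}^{1-\theta}W_\nu^\theta$, and for $f\ge0$ H\"older's inequality gives
\begin{equation}\label{holder}
W_{-\e}f\le(W_{-1}f^r)^{1-\theta}(W_\nu f^{r/p})^\theta .
\end{equation}
Since the kernel $W_{-1}$ is bounded, the claim follows.
\end{proof}

We now describe the parametrix for $-\Delta-z^2$.

\begin{proposition}\label{para}
Fix an integer $M>n$. There are admissible functions $\phi_j$ and regular functions $e_j$ such that, for $d\ge1$, $|z|\ge2$ and $\Im z\ge-1$,
\begin{equation}\label{Phi}
\Phi=c_nz^{\frac{n-3}2}J^{-\frac12}\exp\Bigl(izd+\sum_{j=1}^Mz^{-j}\phi_j\Bigr)
\end{equation}
satisfies $(-\Delta_x-z^2)\Phi=a_0\Phi$, where $a_0=\sum_{j=M}^{2M}z^{-j}e_j$ and $c_n\ne0$. All derivatives of $J$ and $\phi_j$ in $(x,y)$ are bounded on $\{1\le d\le2\}$.

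For $\Im z\ge0$, $|z|\ge2$ and $d\le2$ there is a kernel $H$, holomorphic in $z$, with the following properties.
\begin{enumerate}
\item[(a)] $(-\Delta_x-z^2)H=\delta_y+O(|z|^{n-M})$, and $|H|\le Cd^{2-n}$ for $d\le2/|z|$.
\item[(b)] For $d\ge1/|z|$ we have $H=c_nz^{\frac{n-3}2}J^{-\frac12}e^{izd}(1+b)$, where $|\nabla_{x,y}^kb|\le C_k|z|^{-1}d^{-1-k}$.
\item[(c)] $|H-\Phi|+|\nabla_x(H-\Phi)|\le C|z|^{n-M}$ for $1\le d\le2$.
\end{enumerate}
All these functions are invariant under the isometries of $X$.
\end{proposition}

Let $\chi=\chi(d)$ be smooth, equal to $1$ for $d\le1$ and to $0$ for $d\ge2$. Define $G_0$ and $E$ by
\[
G_0=\chi H+(1-\chi)\Phi,\qquad(-\Delta_x-z^2)G_0=\delta_y+E .
\]
With $\mu=\Im z$, the proposition gives
\begin{align}
|\Phi|&\approx|z|^{\frac{n-3}2}We^{-\mu d+O(d/|z|)},&& d\ge1,\label{Phisize}\\
|E|&\le C|z|^{n-M}We^{(C/|z|-\min(\mu,1))d},&&\mu\ge0.\label{Esize}
\end{align}

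We need the following standard consequence of the oscillatory integral theorems of H\"ormander and Stein.

\begin{lemma}\label{osc}
Let $\la^{-1}\le\rho\le4$, and let $a(x,y)$ be supported in $\rho/2\le d\le2\rho$ with $|\nabla^k_{x,y}a|\le C_k\rho^{-k}$. Then, for $1\le r\le2\le s\le\infty$,
\[
\|e^{\pm i\la d}a\|_{L^r\to L^s}\le C\rho^{n-n\delta}(\la\rho)^{\tau(r,s)-\frac{n-3}2}.
\]
\end{lemma}

\begin{proof}
Multiplying the metric by $\rho^{-2}$ keeps the geometry uniformly bounded, so we may take $\rho=1$. As $r\le s$, it suffices to consider functions supported in a unit ball. The phase $d$ satisfies the $n\times n$ Carleson--Sj\"olin condition. Hence the norm is $O(\la^{-(n-1)/2})$ from $L^2$ to $L^2$, and $O(\la^{-n/q})$ from $L^2$ to $L^q$ for $q=\frac{2(n+1)}{n-1}$; see \cite[\S\S2.1--2.2]{So} and \cite[\S2]{HS}. It is $O(1)$ from $L^1$ or $L^2$ to $L^\infty$. The same bounds hold for the transpose, and we interpolate.
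\end{proof}

\begin{theorem}\label{G0}
Let $1<r<2<s<\infty$ and $n\delta\le2$. If $\Im z\ge0$ and $|z|$ is large, then $\|G_0\|_{L^r\to L^s}\le C|z|^{\sigma(r,s)}$, with an additional factor $\log|z|$ if $\min(r',s)=\frac{2n}{n-1}$.
\end{theorem}

\begin{proof}
Write $e^{izd}=e^{\pm i|z|d}e^{i(z\mp|z|)d}$, where $\pm$ is the sign of $\Re z$. Since $|z\mp|z||\le2\Im z$, the derivatives of order $k$ of the last factor are $O(d^{-k})$ for $d\le2$. Thus Lemma~\ref{osc} applies with $\la=|z|$.

Consider first $\chi H$. For $d\le2/|z|$ it is $O(|z|^{n\delta-2}d^{n\delta-n})$, so this part has norm $O(|z|^{n\delta-2})$ by the Hardy--Littlewood--Sobolev inequality. By Lemma~\ref{osc}, a smooth piece where $d\approx2^k/|z|$, $1\le2^k\le4|z|$, has norm at most $C|z|^{n\delta-2}2^{k\beta}$, where
\[
\beta=\tau+2-n\delta=\max\bigl(1-\tfrac{n+1}2\delta,\ \tfrac n{r'}-\tfrac{n-1}2,\ \tfrac ns-\tfrac{n-1}2\bigr).
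\]
Summing gives the stated bound, except when $\delta=\frac2{n+1}$ and $\min(r',s)>\frac{2n}{n-1}$. Near such a pair, $\beta=1-\frac{n+1}2\delta$ takes both signs. Bourgain's summation lemma \cite{Bo} then gives the restricted weak type bound $C|z|^{n\delta-2}$ at all nearby pairs with $\delta=\frac2{n+1}$. Marcinkiewicz interpolation along this line gives the strong bound, as in \cite{FS}.

Now let $S(z)=(1-\chi)\Phi$. By \eqref{W} and \eqref{Phisize},
\begin{equation}\label{low}
\|S(z)\|_{L^1\to L^\infty}\le C|z|^{\frac{n-3}2},\qquad\Im z\ge-\tfrac12 .
\end{equation}
Fix $\nu>0$ and $1\le p\le2$, and let $\Im z\ge\nu$. By Lemma~\ref{KS}, $S(z)$ maps $L^p$ to $L^2$, and
\[
(-\Delta_x-z^2)S(z)=[\Delta_x,\chi]\Phi+(1-\chi)a_0\Phi .
\]
The $L^p\to L^2$ norm of the first term is $O(|z|^{\tau(p,2)+1})$ by Lemma~\ref{osc}. That of the second is $O(|z|^{n-M})$ by Lemma~\ref{KS}. Since $\dist(z^2,[0,\infty))\ge\nu|z|$ and $\tau\ge-1$,
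\begin{equation}\label{high}
\|S(z)\|_{L^p\to L^2}\le C_\nu|z|^{\tau(p,2)},\qquad\Im z\ge\nu .
\end{equation}

The transpose $S(z)^t$ also satisfies \eqref{low} and \eqref{high}. For \eqref{high}, note that $G_0=G(I+E)$, where $G=(-\Delta-z^2)^{-1}=G^t$. Hence
\[
S^t=S+\chi H-(\chi H)^t+E^tG-GE .
\]
Here $\|GE\|_{L^p\to L^2}=O(|z|^{n-M-1})$. The Neumann series for $(I+E)^{-1}$ and Lemma~\ref{KS} give the same bound for $E^tG$, up to a fixed power of $|z|$; see \eqref{neumann} below. Thus $G_0-G_0^t$ is negligible if $M$ is large. More precisely, the derivation of \eqref{neumann}, with a fixed $\nu$ and for $M\ge2n+2$, gives $|G-G_0|\le C|z|^{-1}W_{\nu'}$ with $\nu'=\min(\nu,1)/4$. Since $G$ is symmetric, $G_0-G_0^t$ obeys the same pointwise bound. By Proposition~\ref{para}(c), so does $S-S^t$, and Lemma~\ref{KS} yields \eqref{high} for $S^t$. From now on, including in the statement of this theorem, we take $M\ge2n+2$.

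We may therefore assume $s\le r'$. Take $\theta,p$ from \eqref{theta} and $\nu=(1-\theta)/(2\theta)$. We apply Stein's interpolation argument to $e^{-\xi^2}S(z+\xi)$, using \eqref{low} on $\Im\xi=-\frac12$ and \eqref{high} on $\Im\xi=\nu$. The point $\xi=0$ corresponds to $(r,s)$. To keep $|z+\xi|\approx|z|$, we use the maximum principle on the rectangle $|\Re\xi|\le|z|/2$ in place of the strip. On its vertical sides, at height $-\frac{1-t}2+t\nu$, the kernel is at most $Ce^{-|z|^2/8}W_{-1}^{1-t}W_{\nu/2}^t$. As in \eqref{holder}, these sides contribute $O(e^{-|z|^2/8})$. Since $(1-\theta)\frac{n-3}2+\theta\tau(p,2)=\tau(r,s)$, we obtain $\|S(z)\|_{L^r\to L^s}\le C|z|^{\tau(r,s)}$.
\end{proof}

\section{Pointwise estimates for the resolvent kernel}

Let $z=\la+i\mu$ with $\la\ge0$ and $\mu>0$, and let $G(x,y)=G(y,x)$ be the kernel of $(-\Delta-z^2)^{-1}$.

\begin{theorem}\label{kernel}
Let $0<\e\le\frac18$ and $N\ge20n$. If $M$ is large enough, then
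\[
|G-G_0|\le C|z|^{-N}W_{-\e}
\]
for all large $|z|$ with $\mu\ge|z|^{-N}$. If $X$ covers a closed manifold, the condition $\mu\ge|z|^{-N}$ can be dropped.
\end{theorem}

This implies \eqref{sharp}. By complex conjugation we may assume $\zeta=z^2$ with $z$ as above, and \eqref{region} gives $\mu\ge|z|^{-2N-2}$. We take $\e$ from Lemma~\ref{KS} and use Theorem~\ref{G0}, noting that $\sigma\ge-1$. Under \eqref{range} we have $\sigma\le0$, and $\sigma<0$ if $\min(r',s)=\frac{2n}{n-1}$. So the upper bounds in Theorems~\ref{cover} and~\ref{general} follow. Real $\zeta$ in \eqref{sob} are obtained as limits.

In the proof, constants and the lower bound for $|z|$ may depend on $M$. Exponents of $|z|$ do not, unless $M$ is displayed. Interior elliptic estimates on balls of radius $1/|z|$ give
\begin{equation}\label{ell}
|v(x)|\le C|z|^{n/2}\|v\|_{L^2(B(x,1))}+C\sup_{B(x,1)}|(\Delta+z^2)v|,
\end{equation}
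and $|\nabla v(x)|\le C|z|\sup_{B(x,1)}|v|$ if $(\Delta+z^2)v=0$ on $B(x,1)$. As $X$ is complete, any $v\in L^2$ with $\Delta v\in L^2$ lies in the domain of $\Delta$. The function $(\chi H-G)(\cdot,y)$ is the resolvent applied to a bounded function supported in $B(y,2)$. It therefore lies in $L^2$. By \eqref{ell} and \eqref{Phisize}, $G-G_0$ is holomorphic in $z$ and bounded on $X\times X$, locally uniformly in $z$.

Suppose first that $\mu\ge\frac12|z|^{-1/2}$, and let $\nu=\frac18|z|^{-1/2}$. Then $|E|\le C|z|^{n-M}W_{2\nu}$ and $|G_0|\le C|z|^n(d^{2-n}\mathbf 1_{d\le1}+W_\nu)$. By \eqref{conv}, the kernel of $G_0E^k$, $k\ge1$, is at most $C|z|^n(C|z|^{n+1-M})^kW_\nu$. So the series $G=G_0\sum_k(-E)^k$ converges, and
\begin{equation}\label{neumann}
|G-G_0|\le C|z|^{2n+1-M}W_\nu .
\end{equation}
This proves the theorem for such $\mu$. For the remaining ones we use a continuity argument, with the hypothesis
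\begin{equation}\label{hyp}
0<\mu\le\la^{-1/2},\qquad|G-G_0|\le\la^{-N}W_{-\e}\quad\text{on }X\times X .
\end{equation}

\begin{lemma}\label{ancona}
Assume \eqref{hyp} with $\la$ large, and let $\alpha=1/(8n+40)$. Then $Q=G/\Phi$ has no zeros for $d\ge2$. If $d\ge4$ and $d(x,x'),d(y,y')\le1$, then
\begin{equation}\label{Q}
\frac{Q(x',y')}{Q(x,y)}=1+O(\la^{-1}),\qquad\frac{Q(x,y)Q(x',y')}{Q(x',y)Q(x,y')}=1+O(e^{-\alpha d}).
\end{equation}
In particular $|G|+|\Phi|\le C\la^{\frac{n-3}2}We^{Cd/\la}$ for $d\ge2$.
\end{lemma}

\begin{proof}
Let $L=(4n+20)\log\la$. By \eqref{hyp} and \eqref{Phisize},
\begin{equation}\label{short}
Q=1+O(\la^{-2n-9}),\qquad2\le d\le5L .
\end{equation}
Since $e^{-2\alpha L}=\la^{-1}$, this settles the case $d\le2L$.

Let $d>2L$ and $m=\lfloor d/L\rfloor$. Let $c$ be the unit speed geodesic with $c(0)=y$ and $c(d)=x$. Put $t_j=jd/m$ and $p_j=c(t_j)$, so that the spacing lies in $[L,2L]$. Let $c(t(w))$ be the point of $c$ nearest to $w$, and set
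\[
U_j=\{|t(w)-t_j|\le3\},\quad V_j=W_{-\e}(\cdot,p_j),\quad\|u\|_j=\sup_{U_j}|u|/V_j,
\]
\[
g_j=|G(p_{j+1},p_j)|\approx\la^{\frac{n-3}2}W(p_{j+1},p_j),\qquad u_{j+1}=\frac{G(\cdot,p_j)}{G(p_{j+1},p_j)} .
\]

We first show that $G$ nearly has rank one between consecutive slabs. Let $w\in U_j$ and $w'\in U_{j+1}$. The segment $[w,w']$ passes within bounded distance of $p_j$ and $p_{j+1}$. By \eqref{mult}, $|\Phi(w',w)|\le Cg_jV_{j+1}(w')V_j(w)$. By \eqref{hyp}, $G-\Phi$ satisfies this bound with an extra factor $\la^{-2n-9}$. The segments $[w,p_j]$ and $[w',p_{j+1}]$ are at least $L-C$ apart, so the second difference \eqref{four} of $\log\Phi$ over their endpoints is $O(\la e^{-L/2})=O(\la^{-2n-9})$. Therefore
\begin{equation}\label{rank}
|G(w',w)-G(p_{j+1},w)u_{j+1}(w')|\le C\la^{-2n-9}g_jV_{j+1}(w')V_j(w).
\end{equation}
Also $\|u_j\|_j\le C$. By \eqref{short} and \eqref{mult}, $|u_j(p_{j+1})|\ge2\la^{-n}g_j$ for $1\le j<m$.

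Next we pass solutions through the slabs. Let $\chi_j(w)$ be a fixed smooth function of
\[
d(w,c(t_j-10))-d(w,c(t_j+10)),
\]
equal to $0$ where this difference is at most $-1$ and to $1$ where it is at least $1$. Comparison with a hyperbolic right triangle shows that $\dist(w,c)+|t-t(w)|-d(w,c(t))$ lies in $[0,\log4]$. Hence $\chi_j=0$ for $t(w)\le t_j-2$, and $\chi_j=1$ for $t(w)\ge t_j+2$. Since $\nabla d$ is regular, $|\nabla\chi_j|+|\Delta\chi_j|\le Ce^{-d(w,p_j)/2}$.

Let $1\le j<m$, and let $u$ be a linear combination of functions $G(\cdot,v)$ with $v\in U_0\cup\dots\cup U_{j-1}$. Applying the resolvent to $(-\Delta-z^2)(\chi_ju)$ gives
\[
u(w')=-\int G(w',w)\,[\Delta,\chi_j]u(w)\,dw,\qquad w'\in U_{j+1}.
\]
By the gradient estimate, \eqref{W} and $\e\le\frac18$,
\[
\int V_j\,|[\Delta,\chi_j]u|\le C\la\|u\|_j\int V_j^2e^{-d(w,p_j)/2}\,dw\le C\la\|u\|_j .
\]
Together with \eqref{rank}, this yields
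\begin{equation}\label{step}
|u(p_{j+1})|\le C\la g_j\|u\|_j,\qquad\|u-u(p_{j+1})u_{j+1}\|_{j+1}\le C\la^{-2n-8}g_j\|u\|_j .
\end{equation}

Let $u=G(\cdot,y')$. We claim that, for $1\le j\le m$,
\begin{equation}\label{cone}
u(p_j)\ne0,\qquad\|u/u(p_j)-u_j\|_j\le\la^{-n-2}.
\end{equation}
For $j=1$ this follows from \eqref{rank} with $w=y'$. If it holds for some $j<m$, the first inequality in \eqref{step}, applied to $u/u(p_j)-u_j$, gives
\begin{equation}\label{grow}
|u(p_{j+1})/u(p_j)|\ge\la^{-n}g_j .
\end{equation}
The second then gives \eqref{cone} for $j+1$.

The same holds for $\tilde u=G(\cdot,y)$. Let $D_j=\|u/u(p_j)-\tilde u/\tilde u(p_j)\|_j$. The function $v=u/u(p_{j+1})-\tilde u/\tilde u(p_{j+1})$ vanishes at $p_{j+1}$. By \eqref{grow} and the first inequality in \eqref{step}, $\|v\|_j\le C\la^{2n+1}g_j^{-1}D_j$. The second gives $D_{j+1}\le C\la^{-7}D_j$. Hence $D_m\le\la^{-m}\le e^{-\alpha d}$.

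We now evaluate at $x'$, where $|u_m(x')|\approx1$. The bound for $D_m$ says that the cross ratio of $G$ in \eqref{Q} is $1+O(e^{-\alpha d})$. The same is true of $\Phi$, by \eqref{four}. Moreover, \eqref{cone}, \eqref{short} and \eqref{four} show in turn that the quotients
\[
\frac{G(x',y')}{G(x,y')},\qquad u_m(x'),\qquad\frac{\Phi(x',p_{m-1})}{\Phi(x,p_{m-1})},\qquad\frac{\Phi(x',y')}{\Phi(x,y')}
\]
agree up to factors $1+O(\la^{-1})$. Reversing $c$ and using the symmetry of $G$, we compare $G(x,y')/G(x,y)$ with $G(p_1,y')/G(p_1,y)$, and then with $\Phi(x,y')/\Phi(x,y)$, in the same way. This proves \eqref{Q}. The last assertion follows by taking unit steps along $[x,y]$.
\end{proof}

\begin{lemma}\label{local}
Let $A\ge1$ and assume \eqref{hyp}. Suppose that $\mu\ge\frac12\la^{-N}$, or that $X$ covers a closed manifold. There is a number $B$, independent of $M\ge N$, such that for large $\la$
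\[
|G-G_0|\le\la^{B-M}\qquad\text{if } d\le A\log\la .
\]
\end{lemma}

\begin{proof}[Proof when $\mu\ge\frac12\la^{-N}$]
Let $I(t)$ be the outward flux of $\Im(\overline\Phi\nabla_x\Phi)$ through the sphere $d(\cdot,y)=t$. By \eqref{Phi}, $I(t)\ge0$ and $I(2)\le C\la^{n-2}$. The divergence theorem gives
\[
I(2)-I(t)=\int_{2\le d\le t}(2\la\mu+\Im a_0)|\Phi|^2\,dx\ge\la\mu\int_{2\le d\le t}|\Phi|^2\,dx .
\]
So $\int_{d\ge2}|\Phi|^2dx\le C\la^{n+N}$ and $\|E(\cdot,y)\|_2\le C\la^{n+N-M}$. The function $v=(G_0-G)(\cdot,y)$ lies in $L^2$ and solves $(-\Delta-z^2)v=E(\cdot,y)$. Thus $\|v\|_2\le C\la^{n+2N-M}$, and we conclude by \eqref{ell}.
\end{proof}

The other case is proved in \S4.

\begin{proof}[Proof of Theorem~\ref{kernel}]
Let $A=4(N+n+2)/\e$. In either case of Lemma~\ref{local}, and for $M$ large, \eqref{hyp} implies
\begin{equation}\label{better}
|G-G_0|\le\la^{-N-1}W_{-\e/2}.
\end{equation}
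For $d\ge A\log\la$ this follows from the last assertion of Lemma~\ref{ancona}. For smaller $d$ it follows from Lemma~\ref{local}, since then $W\ge c\la^{-CA}$.

Fix $\la$. Let $\mu_1$ be the infimum of the numbers $\mu'>0$ such that \eqref{better} holds for $\mu'\le\mu\le2\la^{-1/2}$. By \eqref{neumann}, $\mu_1\le\la^{-1/2}$. Suppose that $\mu_1>\frac12\la^{-N}$, or just that $\mu_1>0$ if $X$ covers a closed manifold. On the disc of radius $\mu_1/2$ about $z_1=\la+i\mu_1$, the holomorphic functions $(G-G_0)(x,y)$ are bounded by some $C_1$ independent of $x,y$. On the upward radius they satisfy \eqref{better}. The two-constants theorem in the disc slit along this radius gives
\[
|G-G_0|\le C_1^{\vartheta}\bigl(\la^{-N-1}W_{-\e/2}\bigr)^{1-\vartheta},
\]
where $\vartheta=\vartheta(z)$ is the harmonic measure of the circle. As $z\to z_1$ we have $\vartheta\to0$. Since $W\ge C^{-1}e^{-Cd}$, \eqref{hyp} holds for all $\mu$ slightly less than $\mu_1$. Then so does \eqref{better}, a contradiction.
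\end{proof}

\section{Uniform resolvent bounds for universal covers}

In this section we prove the remaining case of Lemma~\ref{local}. We assume \eqref{hyp}, and that $X/\Gamma$ is a closed manifold with deck group $\Gamma$. Fix $o\in X$ and write $w=\exp_o(|w|\,\omega(w))$, where $|w|=d(w,o)$. Choose $R_0\ge1$ and $0\le\psi\in C_0^\infty(B(o,R_0))$ with $\sum_\gamma\psi(\gamma x)=1$. Let $R_1=2R_0+10$. Small balls about the points $\gamma o$ are disjoint, so \eqref{W} gives
\begin{equation}\label{orbit}
\sum_{||\gamma o|-T|\le R_0+2}J(\gamma o,o)^{-1}\le C\qquad\text{for large }T .
\end{equation}

Formally $G_0-G=GE$, but this integral need not converge absolutely. We insert a factor $e^{-\eta d}$ and continue analytically to $\eta=0$. Let
\[
\Omega=\{\eta\in\C:|\eta|<\la^{-1/2}\},\qquad\Omega^+=\{\eta\in\Omega:\Re\eta>\tfrac12\la^{-1/2}\},
\]
and for $d\ge2$ define $K_\eta$ and $\Psi_\eta$ by
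\[
K_\eta=e^{-\eta d}G\,\Phi=c_n^2z^{n-3}J^{-1}e^{2i\la d}\,\Psi_\eta .
\]
Here the product is pointwise. By Lemma~\ref{ancona} and Proposition~\ref{adm}, $\Psi_\eta$ satisfies \eqref{Q} with $\la^{-1/2}$ in place of $\la^{-1}$. Also
\begin{equation}\label{Ksize}
|K_\eta|\le C\la^{n-3}W^2e^{(C/\la-\Re\eta)d}.
\end{equation}

Let $\mathcal B$ be the Banach space of Borel functions on $X$ with finite norm
\[
\|b\|=\sup|b|+\la^{-2}[b],\qquad[b]=\sup_{d(w,w')\le1}e^{\alpha|w|}|b(w)-b(w')| .
\]
Unit steps along a segment give
\begin{equation}\label{chain}
|b(w)-b(w')|\le C[b]\,e^{-\alpha\dist(o,[w,w'])}.
\end{equation}

\begin{lemma}\label{cont}
Let $a(x,y)$ be a regular $\Gamma$-invariant function. The functionals
\[
\ell_\eta(b)=\int_{|w|\ge R_1}K_\eta(w,o)\,a(w,o)\,b(w)\,dw,\qquad\eta\in\Omega^+,
\]
extend to a holomorphic map $\Omega\to\mathcal B^*$ with $\|\ell_\eta\|\le C_a\la^n$.
\end{lemma}

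The dynamics enters through the following counting result.

\begin{proposition}\label{count}
There are $c,C>0$ with the following property. Let $T$ be large and $0<\rho\le\beta\le c$. Let $f_1$ on $S_oX\times\R$ and $f_2$ on $S_oX$ be Borel functions, bounded by one, which vary by at most $\beta$ between points at distance at most $\rho$. If $f_1(\omega,t)=0$ for $|t-T|>R_0$, then
\[
\sum_{\gamma\in\Gamma}\frac{f_1(\omega(\gamma o),|\gamma o|)\,f_2(\omega(\gamma^{-1}o))}{J(\gamma o,o)}=\frac{\int f_1\int f_2}{\vol(SX/\Gamma)}+O(\beta+\rho^{-C}e^{-cT}).
\]
\end{proposition}

\begin{proof}[Proof of Lemma~\ref{cont}]
Let $t_0=(3/\alpha)\log\la$ and $\rho=e^{-\kappa t_0}$. Take $T\ge2t_0$ to be a fixed multiple of $\log\la$, so large that $\rho^{-C}e^{-cT}\le\la^{-1}$ in Proposition~\ref{count}. Put $\psi_T(y,w)=\psi(\pi_T(y,w))$ if $d(y,w)\ge T$, and $\psi_T=0$ otherwise. Define
\begin{equation}\label{L}
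\cL_\eta b(w)=\sum_{\gamma\in\Gamma}\psi_T(\gamma o,w)\,\frac{K_\eta(w,\gamma o)}{K_\eta(w,o)}\,b(\gamma^{-1}w),\qquad|w|\ge R_1,
\end{equation}
and $\cL_\eta b(w)=0$ for $|w|<R_1$.

Suppose that $|w|\ge R_1$ and that $\psi_T(y,\cdot)$ is nonzero somewhere within distance one of $w$. Then
\begin{equation}\label{supp}
||y|-T|\le R_0,\qquad d(w,y)\ge|w|+|y|-2R_0-2 .
\end{equation}
So $\pi_k(o,y)$ is at distance at least $|w|+k-2R_0-2$ from $w$. Unit steps along $[o,y]$, together with \eqref{mult}, give
\begin{equation}\label{ratios}
\begin{gathered}
\frac{\Psi_\eta(w,y)}{\Psi_\eta(w,o)}=1+O(T\la^{-1/2}),\qquad\frac{J(w,o)}{J(w,y)}\approx\frac1{J(y,o)},\\
a(w,y)-a(w,o)=O(e^{-|w|/2}).
\end{gathered}
\end{equation}
By \eqref{orbit}, the absolute values of the coefficients in \eqref{L} have a bounded sum.

\smallskip
\emph{Step 1: a recursion.} Let $\eta\in\Omega^+$. In the part of $\ell_\eta(b)$ where $|w|\ge T$, insert $1=\sum_\gamma\psi(\gamma\pi_T(o,w))$, and replace $w$ by $\gamma^{-1}w$ in the term with index $\gamma$. By invariance the result is
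\[
\sum_\gamma\int\psi_T(\gamma o,w)\,K_\eta(w,\gamma o)\,a(w,\gamma o)\,b(\gamma^{-1}w)\,dw .
\]
Hence
\begin{equation}\label{rec}
\ell_\eta(b)=\ell_\eta(\cL_\eta b)+r_\eta(b),
\end{equation}
where $r_\eta$ consists of three terms: the original integral over $R_1\le|w|<T$, the new integrals over $|w|<R_1$, and the error from replacing $a(w,\gamma o)$ by $a(w,o)$ for $|w|\ge R_1$. The first two come from $|w|\le T+C$ in the original variable. By \eqref{Ksize}, \eqref{ratios} and \eqref{W}, all three converge absolutely on the whole of $\Omega$, and $|r_\eta(b)|\le C_a\la^n\sup|b|$.

We shall show that $\|\cL_\eta\|\le\frac12$ on $\mathcal B$ for $\eta\in\Omega$. The family $\cL_\eta$ is pointwise holomorphic, so Cauchy's estimates then make it holomorphic in norm. By \eqref{rec}, $r_\eta(I-\cL_\eta)^{-1}$ is the required extension. From now on $\|b\|\le1$.

\smallskip
\emph{Step 2: the seminorm.} Let $|w|\ge R_1+1$ and $y=\gamma o$, and move $w$ by at most one. By \eqref{jacobi}, $\psi_T(y,w)$ changes by $O(e^{-|w|})$. By \eqref{four}, $d(w,y)-|w|$ and $\log(J(w,o)/J(w,y))$ change by $O(e^{-|w|/2})$. Multiplying cross ratios along $[o,y]$ shows that $\Psi_\eta(w,y)/\Psi_\eta(w,o)$ changes by $O(e^{-\alpha|w|})$. Finally, $b(\gamma^{-1}w)$ changes by at most $C[b]e^{-\alpha(T+|w|)}$. For smaller $|w|$ we just use $\sup|\cL_\eta b|\le C$. Thus
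\[
[\cL_\eta b]\le C\la+C\la^2e^{-\alpha T}\le C\la .
\]

\smallskip
\emph{Step 3: the supremum.} Fix $w$ with $|w|\ge R_1$, and put
\[
F(y)=\psi_T(y,w)\,e^{2i\la(d(w,y)-|w|)}\frac{J(w,o)}{J(w,y)},
\]
\[
f_1(\omega(y),|y|)=J(y,o)F(y),\qquad f_2(\omega)=b(\exp_ot_0\omega).
\]
Both $f_1$ and $f_2$ are bounded. For the terms occurring in \eqref{L}, the segment $\gamma^{-1}[o,w]$ is at distance at least $T-C$ from $o$, by \eqref{supp}. So \eqref{chain} gives $b(\gamma^{-1}w)=f_2(\omega(\gamma^{-1}o))+O(\la^{-1})$. By \eqref{ratios}, $\cL_\eta b(w)$ differs from the sum in Proposition~\ref{count} by $O(T\la^{-1/2})$.

We check that $f_1$ and $f_2$ vary by $O(\la^{-1})$ at scale $\rho$. Rays from $o$ making an angle at most $\rho$ stay within distance one up to time $t_0$. This proves the claim for $f_2$. Next let $F(y)\ne0$, and let the polar coordinates of $y'$ be within $\rho$ of those of $y$. Since $[w,y]$ passes near $o$,
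\[
\dist([y,y'],[o,w])\ge t_0-C,\qquad\dist([y,y'],w)\ge|w|+t_0-C .
\]
By \eqref{four}, $d(w,y)$ and $\log(J(y,o)/J(w,y))$ change by $O(e^{-t_0/2})=O(\la^{-2})$ when $y$ is replaced by $y'$. By \eqref{jacobi}, the point $\pi_T(y,w)=\pi_{d(w,y)-T}(w,y)$ then also moves by $O(\la^{-2})$. This proves the claim for $f_1$.

The main term in Proposition~\ref{count} is small because of the oscillation. In polar coordinates about $w$,
\[
\int f_1=\int_XF(y)\,dy=J(w,o)\int_{S_wX}\int_0^\infty\psi(\exp_wt\omega)\,e^{2i\la(t+T-|w|)}\,dt\,d\omega .
\]
After an integration by parts in $t$, this is at most
\[
\frac1{2\la}\int_X|\nabla\psi(x)|\,\frac{J(w,o)}{J(w,x)}\,dx\le\frac C\la
\]
in absolute value. Hence $\sup|\cL_\eta b|\le C\la^{-1/2}\log\la$. With Step 2, this gives $\|\cL_\eta\|\le\frac12$ for large $\la$.
\end{proof}

\begin{proof}[End of the proof of Lemma~\ref{local}]
By invariance we may assume $|y|\le R_0$. Let $\tilde d$ be a smooth function of $d$ which vanishes for $d\le2$ and equals $d$ for $d\ge3$. Define $E_\eta$ by $(-\Delta_x-z^2)(e^{-\eta\tilde d}G_0)=\delta_y+E_\eta$. It is entire in $\eta$ and equals $E$ at $\eta=0$. For $d\ge3$,
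\[
E_\eta=e^{-\eta d}\Phi\,a_\eta,\qquad a_\eta=a_0+\eta\bigl(\Delta_xd+2\langle\nabla_xd,\nabla_x\log\Phi\rangle\bigr)-\eta^2 .
\]
Thus $a_\eta$ is a linear combination of finitely many fixed regular invariant functions. The coefficients are polynomials in $\eta$, and they are $O(\la^{-M})$ at $\eta=0$.

For $\eta\in\Omega^+$, both $(e^{-\eta\tilde d}G_0-G)(\cdot,y)$ and $E_\eta(\cdot,y)$ lie in $L^2$, so the first is the resolvent applied to the second. With $R_2=A\log\la+R_1$, this reads
\begin{align*}
(e^{-\eta\tilde d}G_0-G)(x,y)={}&\int_{|w|<R_2}G(x,w)E_\eta(w,y)\,dw\\
&+\int K_\eta(w,o)\bigl(a_\eta(w,y)-a_\eta(w,o)\bigr)b_\eta(w)\,dw\\
&+\int K_\eta(w,o)\,a_\eta(w,o)\,b_\eta(w)\,dw,
\end{align*}
where
\[
b_\eta(w)=\mathbf 1_{|w|\ge R_2}\,\frac{G(w,x)}{G(w,o)}\cdot\frac{e^{-\eta d(w,y)}\Phi(w,y)}{e^{-\eta|w|}\Phi(w,o)} .
\]
Unit steps along $[o,x]$ and $[o,y]$ express $b_\eta$ as a product of at most $A\log\la+C$ quotients. By \eqref{Q} and \eqref{Phi}, for large $\la$ each is bounded by a constant independent of $M$. Each changes by $O(\la e^{-\alpha(|w|-R_2)})$ under a unit move of $w$. So $b_\eta$ is holomorphic in $\Omega$ with values in $\mathcal B$, and $\|b_\eta\|\le\la^{B'}$ with $B'$ independent of $M$.

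The first two integrals converge absolutely for all $\eta\in\Omega$, the second because $a_\eta$ is regular. The third extends to $\Omega$ by Lemma~\ref{cont}. The identity therefore persists at $\eta=0$. There the last two terms are $O(\la^{n+B'-M})$. The first is $O(\la^{2n-M}\vol B(o,R_2))$, by \eqref{hyp} and \eqref{Esize}. As this volume is at most a fixed power of $\la$, the lemma follows.
\end{proof}

\section{Sharpness}

\subsection{The exponents}
Let $z=\la+i\mu$, with $0<\mu\le1$, be as in Theorem~\ref{kernel}. That theorem and Proposition~\ref{para}(b) give
\[
G=c_nz^{\frac{n-3}2}J^{-\frac12}e^{izd}\bigl(1+O((\la d)^{-1})\bigr),\qquad\la^{-1}\le d\le1 .
\]
Testing on the indicator function of $B(y,c/\la)$, with $c$ small, we get for all $1<r,s<\infty$
\[
\|G\|_{L^r\to L^s}\gtrsim\la^{\frac{n-3}2-\frac n{r'}}\bigl\|d^{-\frac{n-1}2}\bigr\|_{L^s(C/\la\le d\le1/2)}\gtrsim\la^{n\delta-2}+\la^{\frac{n-3}2-\frac n{r'}} .
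\]
There is an extra factor $(\log\la)^{1/s}$ if $s=\frac{2n}{n-1}$. By duality we may interchange $r'$ and $s$.

Next take Fermi coordinates $(t,x')$ along a geodesic. Let $f=e^{i\la t}$ on the tube $0\le t\le\frac14$, $|x'|\le c\la^{-1/2}$, and $f=0$ elsewhere. Then $|Gf|\gtrsim\la^{-1}$ on the corresponding tube with $\frac12\le t\le\frac34$. Hence $\|G\|_{L^r\to L^s}\gtrsim\la^{\frac{n-1}2\delta-1}$. This completes the proof of Theorem~\ref{size}.

These bounds show that all the conditions in \eqref{range} are necessary in Theorem~\ref{cover}, apart from $r<2<s$. By duality it remains to exclude $s\le2$. Take $f\in C_0^\infty$ whose spectral measure for $-\Delta$ charges $(\Lambda,\infty)$. For almost every $t$ with respect to this measure, $u=(\Delta+t+i\eta)^{-1}f$ satisfies $\|u\|_2\to\infty$ as $\eta\searrow0$. If $s\le2$, elliptic estimates on unit balls give $\|u\|_2\le C_t(\|u\|_s+\|f\|_2)$, so \eqref{res} fails. Theorem~\ref{cover} is proved.

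\subsection{The region in Theorem~\ref{general}}
We build radial quasimodes by a resonant perturbation of $\mathbb H^n$. The idea goes back to von Neumann and Wigner. For its use in constructing embedded eigenvalues on manifolds see Kumura \cite{Ku} and Jitomirskaya and Liu \cite{JL}.

Consider the metric $dt^2+f(t)^2d\omega^2$ on $\R^n$, with $f=\sinh t$ near $0$ and
\[
m=(n-1)f'/f=(n-1)\coth t+\sum_km_k,\qquad m_k\in C_0^\infty((\ell_k,2\ell_k)).
\]
Here $h_k=h(\la_k^2)$ and $\ell_k=h_k^{-1/2}$, and the $\la_k\to\infty$ are chosen successively. At stage $k$ let $\tilde m=(n-1)\coth t+\sum_{j<k}m_j$. Take $\la=\la_k\ge\int_1^\infty|\tilde m'|$ so large that $\ell=\ell_k>2\ell_{k-1}+1$.

Let $u$ be a real nonzero solution of $u''+mu'+\la^2u=0$ on $(0,2\ell+1]$ which is regular at the origin. Write $u=\varrho\cos\theta$ and $u'=-\la\varrho\sin\theta$. Then
\[
\theta'=\la-\tfrac12m\sin2\theta,\qquad(\log f^{n-1}\varrho^2)'=m\cos2\theta .
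\]
Fix $0\le\beta\in C_0^\infty((1,2))$, not identically zero. Set $m_k=-\ell^{-1/2}\beta(t/\ell)\cos2\theta$, where $\theta$ is found by inserting this expression in the first equation.

We have $|m_k^{(j)}|\le C_jh_k^{1/4}\la_k^j$, which tends to zero for each $j$. The curvature tensor is a combination of $g\wedge g$ and $dt^2\wedge g$ whose coefficients are linear in $f''/f$ and $(1-f'^2)/f^2$, and $\nabla dt=(f'/f)(g-dt^2)$. So \eqref{geom} holds, and $\sup|K+1|$ is as small as we wish if the $\la_k$ are large.

The quantity $\mathcal E=f^{n-1}\varrho^2(1-\frac{\tilde m}{2\la}\sin2\theta)$ satisfies, for $t\ge1$,
\[
(\log\mathcal E)'=(1+O(\la^{-1}))\,m_k\cos2\theta+O(|\tilde m'|/\la).
\]
Since $\theta'\approx\la$, it follows that $\mathcal E\approx\mathcal E(1)$ on $[1,2]$, that $\mathcal E\le C\mathcal E(1)$ on $[1,2\ell]$, and that $\mathcal E\le Ce^{-c\sqrt\ell}\mathcal E(1)$ on $[2\ell,2\ell+1]$. Normalize $u$ in $L^2(\{t\le2\})$, so that $\mathcal E(1)\le C$, and cut it off in $[2\ell,2\ell+1]$. With $\zeta_k=\la_k^2+ih_k$, the resulting $v_k\in C_0^\infty$ satisfies
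\[
\|v_k\|_q\gtrsim1\quad(q\ge2),\qquad\|(\Delta+\zeta_k)v_k\|_2^2\lesssim h_k^2\ell_k+\la_k^2e^{-c\sqrt{\ell_k}}\lesssim h_k^{3/2}.
\]

Let $R=(\Delta+\zeta_k)^{-1}$ and $\frac2q=\frac1{r'}+\frac1s$. The kernel of $R$ is symmetric, so interpolation gives $\|R\|_{q'\to q}\le\|R\|_{r\to s}$. Since $2ih_kRR^*=R^*-R$,
\[
h_k^{-3/2}\lesssim\|R\|_{2\to q}^2\le h_k^{-1}\|R\|_{r\to s}.
\]
Thus $\|R\|_{r\to s}\to\infty$, which completes the proof of Theorem~\ref{general}.

\section{Appendix: Proof of the Propositions}

\subsection{Proof of Proposition~\ref{adm}}
Fix $y$, and write $t=d(\cdot,y)$ and $\partial=\nabla_{\nabla t}$. By \eqref{geom}, all derivatives of $d$ and $\log J$ are uniformly bounded for $1\le d\le C$. The Hessian $\nabla^2t$ annihilates $\nabla t$, and for $t\ge1$ its other eigenvalues lie in $[1,C]$. Let $\mathcal S$ act on $k$-tensors as the sum of the actions of $\nabla^2t$ in each slot. The line spanned by $dt^{\otimes k}$ is parallel along rays from $y$, and $\mathcal S\ge1$ on its orthogonal complement. Gronwall's inequality therefore gives the following, for $0\le\theta<1$.

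\begin{itemize}
\item[$(*)$] If $(\partial+\mathcal S)U$ and $\langle U,dt^{\otimes k}\rangle$ are $O(e^{-\theta t})$ for $t\ge t_1\ge1$, and $U=O(1)$ at $t=t_1$, then $U=O(e^{-\theta t})$.
\end{itemize}

Differentiate $|\nabla t|^2=1$ a total of $k\ge3$ times and commute derivatives. This expresses $(\partial+\mathcal S)\nabla^kt$ as a polynomial in the $\nabla^jt$, $1\le j<k$, and in the curvature and its derivatives. The radial component of $\nabla^kt$ vanishes. By induction and $(*)$ with $\theta=0$, every $\nabla^kt$, $k\ge1$, is bounded for $t\ge1$.

If $t'=d(\cdot,y')$ with $d(y,y')\le1$, angle comparison gives $|\nabla t-\nabla t'|\le Ce^{-t}$. By interpolation on unit balls, a tensor field with bounded derivatives which is $O(e^{-\theta t})$ for all $\theta<1$ has derivatives with the same decay. So $\nabla d$ is regular.

Now let $\partial F=f$, with $f$ regular. Differentiating $k\ge1$ times shows that $(\partial+\mathcal S)\nabla^kF-\nabla^kf$ is a linear combination of the $\nabla^jF$, $1\le j<k$, with bounded coefficients. The radial component of $\nabla^kF$ is $\partial^{k-1}f$. So each $\nabla^kF$ is bounded, by $(*)$.

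For $k=1$ the equation is $(\partial+\mathcal S)\nabla F=\nabla f$. Subtract the same equation for the center $y'$, and let $U=\nabla F(\cdot,y)-\nabla F(\cdot,y')$. Since $\nabla d$ and $f$ are regular, $U$ satisfies the hypotheses of $(*)$ for every $\theta<1$. Interpolating as before, we find that $\nabla F$ is regular. This applies to $\log J$, because $\partial\log J=\Delta t$. We have proved (a).

For \eqref{four}, let $u_0\in[x,x']$ and $v_0\in[y,y']$ realize the distance $D$. For $u\in[x,x']$ and $v\in[y,y']$ we have $d(u,v)\ge D+d(u,u_0)+d(v,v_0)-C$. Unit steps along $[y,y']$ give
\[
|\nabla F(u,y)-\nabla F(u,y')|\le Ce^{-(D+d(u,u_0))/2},
\]
and we integrate over $u\in[x,x']$. A unit move of $x$ changes $F$ by $O(1)$, since $\nabla_xF$ is bounded. For a unit move of $y$, apply \eqref{four} with $x'=\pi_4(y,x)$. \qed

\subsection{Proof of Proposition~\ref{para}}
We use Hadamard's construction; see \cite[\S17.4]{Ho} and \cite{DKS}. Let
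\[
F_\nu(t)=c_{n,\nu}\,(z/t)^{\frac n2-\nu-1}H^{(1)}_{\frac n2-\nu-1}(zt)
\]
be the radial kernel of $\nu!\,(-\Delta_{\R^n}-z^2)^{-\nu-1}$. Since $\exp_y$ is a diffeomorphism, the Hadamard coefficients $u_\nu(x,y)$ are smooth on all of $X\times X$, with $u_0=(d^{n-1}/J)^{1/2}$. They are invariant under isometries. By \eqref{geom}, their derivatives are bounded where $d$ is bounded. The sum $H=\sum_{\nu\le M}u_\nu F_\nu(d)$ satisfies
\begin{equation}\label{had}
(-\Delta_x-z^2)H=\delta_y-(\Delta_xu_M)F_M(d).
\end{equation}
For $|z|t\le2$ we have $|F_\nu|\le Ct^{2-n}$ and $|F_M|\le C|z|^{n-2-2M}$. For $|z|t\ge1$ we have the Hankel expansions
\[
F_\nu(t)\sim z^{\frac{n-3}2-\nu}\,t^{\nu-\frac{n-1}2}e^{izt}\sum_{k\ge0}c_{n,\nu,k}(zt)^{-k},
\]
which may be differentiated termwise. These facts give (a) and (b), with $c_n=c_{n,0,0}$.

Insert the expansions in $\sum_{\nu\ge0}u_\nu F_\nu$ and take the formal logarithm. The series takes the form $c_nz^{\frac{n-3}2}\exp(izd+\sum_{j\ge0}z^{-j}\phi_j)$, with $\phi_0=-\frac12\log J$. This defines the $\phi_j$. It also gives (c) and the bounds on $\{1\le d\le2\}$. Since \eqref{had} holds for every $M$, the formal series solves the Helmholtz equation off the diagonal. Equating powers of $z$, we find
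\[
2i\,\partial\phi_{j+1}+\Delta\phi_j+\sum_{k+l=j}\langle\nabla\phi_k,\nabla\phi_l\rangle=0,\qquad j\ge0,
\]
where the inner product is extended bilinearly. By induction and Proposition~\ref{adm}(a), every $\phi_j$ is admissible. For the truncated series \eqref{Phi} the same computation gives $(-\Delta_x-z^2)\Phi=a_0\Phi$, with
\[
a_0=-z^{-M}\Delta\phi_M-\sum_{k,l\le M,\ k+l\ge M}z^{-k-l}\langle\nabla\phi_k,\nabla\phi_l\rangle .
\]
The coefficients are regular, as required. \qed

\subsection{Proof of Proposition~\ref{count}}
We follow the thickening argument of Margulis \cite{Ma}. The geodesic flow $g^t$ on $SX/\Gamma$ is a smooth contact Anosov flow. Liverani's theorem \cite[\S2]{Li} states that there are $c,C>0$ such that, for $C^1$ functions $F_1,F_2$, Liouville measure and $t\ge0$,
\begin{equation}\label{mix}
\Bigl|\int F_1\,(F_2\circ g^t)-\frac{\int F_1\int F_2}{\vol(SX/\Gamma)}\Bigr|\le Ce^{-ct}\|F_1\|_{C^1}\|F_2\|_{C^1}.
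\end{equation}

By \eqref{orbit}, mollifying $f_1,f_2$ at scale $\rho$ changes both sides of the assertion by $O(\beta)$. So we may assume that their gradients are $O(\rho^{-1})$, and that $f_1=0$ for $|t-T|>R_0+1$. Take $0\le\varphi\in C_0^\infty(B(o,\rho^2))$ with $\int\varphi=1$ and $\|\varphi\|_{C^1}\le C\rho^{-2n-2}$. Identify the unit spheres over this ball with $S_oX$ by radial parallel transport, and put
\[
F_1^t(x,\omega)=\varphi(x)f_1(\omega,t),\qquad F_2(x,\omega)=\varphi(x)f_2(-\omega).
\]
We regard these as functions on $SX/\Gamma$. By \eqref{mix},
\[
\int\!\!\int_{SX/\Gamma}F_1^t\,(F_2\circ g^t)\,dt=\frac{\int f_1\int f_2}{\vol(SX/\Gamma)}+O(\rho^{-C}e^{-cT}).
\]
On the other hand, unfolding and substituting $y=\exp_x(t\omega)$ turns the left side into
\[
\sum_\gamma\iint\varphi(x)\varphi(\gamma^{-1}y)\,f_1(\omega_{x,y},d(x,y))\,f_2(\omega_{\gamma^{-1}y,\gamma^{-1}x})\,\frac{dx\,dy}{J(x,y)},
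\]
where $\omega_{x,y}$ is the direction at $x$ of $[x,y]$. Here $x$ is within $\rho^2$ of $o$, and $y$ is within $\rho^2$ of $\gamma o$. By Proposition~\ref{adm} and \eqref{jacobi}, replacing them by $o$ and $\gamma o$ changes the two directions, $d$ and $\log J$ by $O(\rho^2)$. By \eqref{orbit} the total error is $O(\rho)$, and what remains is the sum in the proposition. \qed

\end{document}
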